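\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\HH{\mathbb H}
\def\fa{\mathfrak a}\def\fc{\mathfrak c}\def\fg{\mathfrak g}
\def\fk{\mathfrak k}\def\fl{\mathfrak l}\def\fm{\mathfrak m}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cJ{\mathcal J}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\ga{\alpha}\def\gf{\varphi}\def\gl{\lambda}\def\vt{\vartheta}\def\ep{\epsilon}
\def\fadc{\fa_\C^*}\def\hH{\widehat{\HH}}
\def\PW{\mathrm{PW}}\def\End{\mathrm{End}}\def\Ind{\mathrm{Ind}}
\def\tr{\mathrm{tr}}\def\sym{\mathrm{sym}}\def\Re{\mathrm{Re}\,}
\def\inp#1#2{\langle #1,#2\rangle}

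\title[Derivatives in the Paley--Wiener theorem]
{The order of the derivatives in the Paley--Wiener theorem for real reductive Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

The Paley--Wiener theorems of J.~Arthur \cite{Ar} and P.~Delorme \cite{D2} characterize Fourier transforms by conditions on derivatives of arbitrary order. E.~P.~van den Ban and S.~Souaifi \cite{BS} proved that the two sets of conditions are equivalent. We show that both are equivalent to a much smaller set, and we determine, for every group, the order of differentiation that is needed. It is zero if the restricted root system is reduced, and one otherwise. As in \cite{BS}, neither Paley--Wiener theorem is used in the proof.

Let $G$ be a group of the Harish-Chandra class, with maximal compact subgroup $K$ and minimal parabolic subgroup $P_0=MAN$. Let $\Sigma$ be the root system of $\fa$ in $\fg$, and $\Pi$ the set of simple roots. For $\xi\in M^\wedge$ and $\gl\in\fadc$, the principal series module $\pi_{\xi,\gl}$ is realized on a space $V_\xi$ of $K$-finite functions on $K$. Put
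$$
\cS=\oplus_\xi\,\End(V_\xi)_{K\times K},\qquad \cF=\cO(\fadc)\otimes\cS,
$$
where the subscript indicates $K\times K$-finite elements. Each $f$ in the space $C_c^\infty(G,K)$ of bi-$K$-finite test functions has a Fourier transform $\hat f\in\cF$, given by $\hat f(\xi,\gl)=\pi_{\xi,\gl}(f)$.

An Arthur--Campoli relation is a functional
\begin{equation}\label{e:rel}
\gf\mapsto\sum_{i=1}^n\psi_i(\partial_{u_i}\gf(\gl_i)),\qquad
\psi_i\in\cS^*_{K\times K},\quad u_i\in S(\fa^*),\quad\gl_i\in\fadc,
\end{equation}
which vanishes on all Fourier transforms, or equivalently on the family $\pi_{\xi,\gl}(x)$ for every $x\in G$. It has order at most $d$ if all $u_i$ have degree at most $d$. Let $\cF^A\subset\cF$ be the common kernel of all relations, and $\cF^{(d)}$ that of the relations of order at most $d$. Intersecting with $\PW(\fa)\otimes\cS$, where $\PW(\fa)$ is the Euclidean Paley--Wiener space, we obtain spaces $\PW^A(G,K)$ and $\PW^{(d)}(G,K)$. Arthur's theorem, in the form given in \cite{BSch1}, says that $\PW^A(G,K)$ is the image of $C_c^\infty(G,K)$. Delorme's space $\PW^D(G,K)$ is defined by means of the subquotients of direct sums of successive derivatives of generalized principal series. By \cite[Thm.~5.11]{BS}, projection onto the $P_0$-component maps it isomorphically onto $\PW^A(G,K)$.

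We consider the following two conditions on $\gf\in\cF$. In the second, $\ga\in\Pi$, and for a holomorphic family of operators $\Psi$ we write
$\Psi^{(\ga)}=\left(\begin{smallmatrix}\Psi&\partial_\ga\Psi\\0&\Psi\end{smallmatrix}\right)$.
\begin{enumerate}
\item[(E)] For each irreducible $(\fg,K)$-module $X$ there is an operator $\gf(X)$ on $X$ such that $\gf(\xi,\gl)\,T=T\,\gf(X)$ for all $\xi,\gl$ and all embeddings $T\colon X\to\pi_{\xi,\gl}$.
\item[(D$_\ga$)] For each finite sequence $(\xi_i,\gl_i)$ with all $\gl_i$ on one complex line parallel to $\ga$, the operator $\oplus_i\,\gf^{(\ga)}(\xi_i,\gl_i)$ preserves all submodules of $\oplus_i\,\pi^{(\ga)}_{\xi_i,\gl_i}$.
\end{enumerate}
Our main result, Theorem \ref{t:main}, states that \emph{$\gf$ belongs to $\cF^A$ if and only if it satisfies {\rm(E)}, and {\rm(D$_\ga$)} for those $\ga\in\Pi$ for which $2\ga$ is a root.} In particular $\PW^A(G,K)=\PW^{(1)}(G,K)$ for every $G$. If $\Sigma$ is reduced, only (E) remains: a function of Paley--Wiener growth is a Fourier transform as soon as it is well defined on irreducible modules. If $\Sigma$ is not reduced, we show that $\PW^{(0)}(G,K)$ is strictly larger than $\PW^A(G,K)$. For split groups we also obtain a description by explicit divisibility conditions, see Corollary \ref{c:split}.

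Explicit descriptions for arbitrary $K$-types were known for special groups. They are due to Ehrenpreis and Mautner \cite{EM} for $\mathrm{SL}(2,\R)$, to Zhelobenko \cite{Zh} for complex groups, and to Delorme \cite{D1} for groups with one conjugacy class of Cartan subgroups. The closest work since \cite{BS} that we know of is that of Olbrich and Palmirotta \cite{OP}. They make Delorme's conditions explicit for $\mathrm{SL}(2,\R)^d$ and $\mathrm{SL}(2,\C)$, and announce the same for $\mathrm{SO}(1,n)$. They also extract from Delorme's proof a sufficiency criterion in real rank one, which involves the order of vanishing of the Knapp--Stein operator. Relations with derivatives go back to Campoli's work in rank one \cite{Ca}, and we do not claim as new that they can be needed for a particular group such as $\mathrm{SU}(2,1)$.

Section \ref{s:prelim} recalls from \cite{BS} the description of $\cF^A$ by the Hecke algebra, on which all that follows is based. In Section \ref{s:red} we prove that the relations for $G$ follow from those for the rank one subgroups attached to the simple roots. This is a converse to the induction of relations of \cite[Lemma III.2.3]{Ar} and \cite[\S6]{BSch2}. We pass to symbols and prove a restriction theorem of Chevalley type. This method is familiar from generalizations of the Harish-Chandra isomorphism, see \cite{KNV} and \cite{Od}.

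In Section \ref{s:one} we treat rank one by a Wronskian argument of the kind used for the Maass--Selberg relations and in scattering theory. The bound comes from the fact that the Plancherel density and the asymptotic expansions of matrix coefficients both have simple poles. For $\mathfrak{so}(n,1)$ these poles never coincide. Section \ref{s:sharp} shows that the bound cannot be lowered, and Section \ref{s:main} combines the results.

\section{Notation and preliminaries}\label{s:prelim}

Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, $\theta$ the Cartan involution and $W$ the Weyl group of $\Sigma$. We write $k\cdot Y$ for $\mathrm{Ad}(k)Y$, and $\cP(\cdot)$ for complex valued polynomial functions. By means of an invariant form on $\fg$ which is positive on $\fp$, we identify $\fa^*$ with $\fa$ and $S(\fp)$ with $\cP(\fp)$. The space $V_\xi$ consists of the $K$-finite functions with $v(mk)=\xi(m)v(k)$. The action $\pi_{\xi,\gl}$ is right translation on the extensions $v_\gl(nak)=a^{\gl+\rho}v(k)$.

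By the Peter--Weyl theorem, $\cS$ is the space of $K\times K$-finite operators on $C(K)$ which commute with left translation by $M$. We identify these operators with their integral kernels. Thus $\gf\in\cF$ is a scalar function $\gf(\gl;k,k')$, unchanged when $(k,k')$ is replaced by $(mk,mk')$ with $m\in M$, and $\gf(\xi,\gl)$ is the associated integral operator on $V_\xi$. For suitable Haar measures,
\begin{equation}\label{e:kernel}
\hat f(\gl;k,k')=\int_A\int_N f(k^{-1}ank')\,a^{\gl+\rho}\,dn\,da.
\end{equation}

Put $\cR=\cP(\fadc)\otimes\cS$. Let $\HH$ be the Hecke algebra of bi-$K$-finite distributions supported in $K$, and $\hH$ its Fourier image. For a finite set $\vt\subset K^\wedge$, let $P_\vt$ be the projection onto the $K$-types in $\vt$. We put $\cF_\vt=P_\vt\cF P_\vt$, and define $\cR_\vt$, $\HH_\vt$ and $\hH_\vt$ likewise. The set $\Xi_\vt$ of $\xi$ with $(V_\xi)_\vt\neq0$ is finite. The spaces $\cF^{(d)}$ are $K\times K$-invariant.

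The following is \cite[Prop.~1.2 and Cor.~5.4]{BS}.

\begin{lemma}\label{l:BS}
Let $\pi$ be an admissible representation of $G$ of finite length. Then $\pi(C_c^\infty(G,K))=\pi(\HH)$. This space consists of the $K\times K$-finite operators $T$ such that $T^{\oplus n}$ preserves all $(\fg,K)$-submodules of $\pi^{\oplus n}$, for all $n$.
\end{lemma}

\begin{cor}\label{c:jets}
A function $\gf\in\cF_\vt$ belongs to $\cF^{(d)}$ if and only if, for every finite set $\Lambda\subset\fadc$, some element of $\hH_\vt$ has the same $d$-jets as $\gf$ on $\Lambda$. In particular, the elements of $\cF^{(0)}$ satisfy {\rm(E)}, and those of $\cF^{(1)}$ satisfy all {\rm(D$_\ga$)}.
\end{cor}

\begin{proof}
Apply the lemma to the sum over $\Xi_\vt\times\Lambda$ of the representations on $d$-jets of the principal series. It shows that the relations of order at most $d$ on $\Lambda$, restricted to $\cF_\vt$, form the annihilator of $\hH_\vt$ in the dual of a finite dimensional space of jets. This gives the first assertion. For the second, note that one embedding determines $\gf(X)$, so that (E) may be checked on two embeddings at a time.
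\end{proof}

\begin{lemma}\label{l:symbol}
We have $\hH\subset\cR$. The homogeneous parts of degree $n$ of the elements of $\hH$ of degree at most $n$ are exactly the functions
\begin{equation}\label{e:symbol}
(\gl;k,k')\mapsto\sigma(k^{-1}\cdot\gl,\,k^{-1}k'),
\end{equation}
where $\sigma\in\cP(\fp)\otimes C(K)_K$ is homogeneous of degree $n$.
\end{lemma}

\begin{proof}
The map $p\otimes\phi\mapsto\sym(p)*\phi$, where $\sym$ is symmetrization, is a linear isomorphism from $S(\fp)\otimes C(K)_K$ onto $\HH$, see \cite[Ch.~I]{KV}. The kernel of $\phi$ is $\phi(k^{-1}k')$. For $Y\in\fp$, the operator $\pi_{\xi,\gl}(Y)$ is multiplication by $\inp{k^{-1}\cdot\gl}{Y}$ plus an operator independent of $\gl$. Hence an element with leading term $\sigma$ of degree $n$ has a transform of degree at most $n$, whose part of degree $n$ is \eqref{e:symbol}. This part is non-zero, because $K\cdot\fa=\fp$.
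\end{proof}

We give $\cF_\vt$ the topology in which a basic neighborhood of $0$ consists of the functions whose $n$-jets vanish on a finite set. A bar denotes closure in this topology. By Corollary \ref{c:jets}, $\cF^A\cap\cF_\vt$ is the closure of $\hH_\vt$.

The center $Z$ of $U(\fg)$ acts on $\cR_\vt$ through multiplication by the infinitesimal character of $\pi_{\xi,\gl}$. By the Harish-Chandra isomorphism, $\cR_\vt$ is a finitely generated $Z$-module. It contains $\hH_\vt$ as a submodule.

\begin{lemma}\label{l:closure}
Let $\cB_1,\cB_2$ be $Z$-submodules of $\cR_\vt$. Then $\overline{\cB_1}\cap\cR_\vt=\cB_1$ and $\overline{\cB_1}\cap\overline{\cB_2}=\overline{\cB_1\cap\cB_2}$. In particular, $\cF^A\cap\cR=\hH$.
\end{lemma}

\begin{proof}
If $I$ is a cofinite ideal of $Z$, then $I\cR_\vt$ is a cofinite $\cP(\fadc)$-submodule of $\cR_\vt$, hence open in $\cR_\vt$. Conversely, each basic neighborhood of $0$ in $\cR_\vt$ is a cofinite $Z$-submodule, hence contains some $I\cR_\vt$. The first equality now follows from Krull's intersection theorem.

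Let $\gf\in\overline{\cB_1}\cap\overline{\cB_2}$, and let $I$ be cofinite. By the Artin--Rees lemma, $(\cB_1+\cB_2)\cap I^n\cR_\vt\subset I\cB_1+I\cB_2$ for some $n$. Take $b_i\in\cB_i$ so close to $\gf$ that $b_1-b_2\in I^n\cR_\vt$, and write $b_1-b_2=c_1-c_2$ with $c_i\in I\cB_i$. Then $b_1-c_1$ lies in $\cB_1\cap\cB_2$. It is as close to $\gf$ as we wish, for suitable $I$ and $b_i$.
\end{proof}

\section{Reduction to real rank one}\label{s:red}

\subsection{Slices}
For $\ga\in\Pi$, let $\fg(\ga)$ be the subalgebra generated by the root spaces $\fg_{\pm\ga}$, and $G_\ga$ the corresponding analytic subgroup. It is closed and simple, with finite center and real rank one. We put $K_\ga=K\cap G_\ga$ and $M_\ga=M\cap G_\ga$, and write $\cF_\ga$, $\hH_\ga$, etc., for the objects attached to $G_\ga$. The parabolic subgroup attached to $\ga$ is $P_\ga=MG_\ga A^\ga N^\ga$, where $A^\ga=\exp\ker\ga$.

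Let $\ga^\perp\subset\fadc$ be the orthocomplement of $\ga$. The \emph{$\ga$-slices} of $\gf\in\cF$ are the functions $\gf_{\nu,k,k'}\in\cF_\ga$, for $\nu\in\ga^\perp$ and $k,k'\in K$, defined by
$$
\gf_{\nu,k,k'}(z;u,u')=\gf(\nu+z\ga;uk,u'k'),\qquad z\in\C,\quad u,u'\in K_\ga.
$$

\begin{lemma}\label{l:ind}
The $\ga$-slices of the transform of $f\in C_c^\infty(G,K)$ are transforms of functions in $C_c^\infty(G_\ga,K_\ga)$. The $\ga$-slices of an element of $\cF^A$ belong to $\cF_\ga^A$.
\end{lemma}

\begin{proof}
By \eqref{e:kernel}, $\hat f_{\nu,k,k'}$ is the transform of
$$
x\mapsto\int_{A^\ga}\int_{N^\ga}f(k^{-1}xank')\,a^{\nu+\rho}\,dn\,da.
$$
The second assertion follows, since any finite set of jets of an element of $\cF^A$ is matched by some $\hat f$.
\end{proof}

Let $\cB_\ga$ be the space of $p\in\cR$ all of whose $\ga$-slices belong to $\hH_\ga$. By Lemmas \ref{l:ind} and \ref{l:closure}, it contains $\hH$.

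\begin{lemma}\label{l:B}
The space $\cB_\ga$ is a $Z$-submodule of $\cR$. If all $\ga$-slices of $\gf\in\cF_\vt$ belong to $\cF_\ga^A$, then $\gf\in\overline{\cB_\ga\cap\cR_\vt}$.
\end{lemma}

\begin{proof}
The Levi algebra of $P_\ga$ is a sum of ideals $\fl=\fg(\ga)\oplus\fc\oplus\ker\ga$, with $\fc\subset\fm$. The action of $Z$ factors through the Harish-Chandra homomorphism into $Z(\fl)=Z(\fg(\ga))\otimes Z(\fc)\otimes S(\ker\ga)$. The first factor acts on each slice by the infinitesimal characters of $G_\ga$, and the third by a scalar. The second acts by left differentiation in $k$. As $\fc$ centralizes $K_\ga$, it replaces each slice by a linear combination of slices. Thus all three factors preserve $\cB_\ga$.

Fix $n$ and finite sets $\Lambda_1\subset\ga^\perp$ and $\Lambda_2\subset\C$. Let $j$ assign to an element of $\cF_\ga$ its $n$-jets on $\Lambda_2$. Then $j(\cF^A_\ga)=j(\hH_\ga)$, and we choose a $K_\ga\times K_\ga$-equivariant linear right inverse $s\colon j(\hH_\ga)\to\hH_\ga$. The function $\nu\mapsto sj(\gf_{\nu,k,k'})$ is holomorphic, with values in a fixed finite dimensional subspace of $\hH_\ga$. Apply to it a linear map $\cO(\ga^\perp)\to\cP(\ga^\perp)$ which preserves $n$-jets on $\Lambda_1$. By equivariance of $sj$, the result is the family of slices of a function $p(\gl;k,k')$. This function is polynomial in $\gl$, has its $K$-types among those of $\gf$, and has the same $n$-jets as $\gf$ on $\Lambda_1+\Lambda_2\ga$.

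Conjugation by $M$ preserves the Iwasawa decomposition of $G_\ga$, hence preserves $\hH_\ga$. Therefore $\int_Mp(\gl;mk,mk')\,dm$ belongs to $\cB_\ga\cap\cR_\vt$. It still has the required jets.
\end{proof}

\subsection{A restriction theorem}
Put $\fq_\ga=(\fg(\ga)\cap\fp)\oplus\ker\ga=K_\ga\cdot\fa$.

\begin{lemma}\label{l:polar}
Let $F\in C(K/M)_K\otimes\cP(\fa)$. Assume that for all $\ga\in\Pi$ and $k\in K$ there is a polynomial $g_\ga(k,\cdot)$ on $\fq_\ga$ with
$$
F(ku,H)=g_\ga(k,u\cdot H),\qquad u\in K_\ga,\quad H\in\fa.
$$
Then $F(k,H)=g(k\cdot H)$ for a unique $g\in\cP(\fp)$.
\end{lemma}

\begin{proof}
The group $N_K(\fa)$ is generated by $M$ and by representatives in the $K_\ga$ of the simple reflections. Hence $F(kw,H)=F(k,w\cdot H)$ for $w\in N_K(\fa)$.

Let $\Delta\in\cP(\fa)$ be the product of the indivisible positive roots. Let $f_j$ be real homogeneous free generators of $\cP(\fp)^K\simeq\cP(\fa)^W$. On $\fa$ their gradients take values in $\fa$, and their Jacobian is a non-zero multiple of $\Delta$. Fix a regular $H_0\in\fa$. By Cramer's rule there are $c_j\in\Delta^{-1}\cP(\fa)$ with
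$$
k\cdot H_0=\sum_jc_j(H)\,\nabla f_j(k\cdot H).
$$
Every $K$-finite function on $K/M$ is a polynomial in $k\cdot H_0$, by the Stone--Weierstrass theorem. Hence $F(k,H)=\sum_ia_i(H)\,b_i(k\cdot H)$ with $a_i\in\cP(\fa)[\Delta^{-1}]$ and $b_i\in\cP(\fp)$. By averaging over $N_K(\fa)$ we may take the $a_i$ to be $W$-invariant. It follows that
$$
q(k\cdot H)\,F(k,H)=p(k\cdot H)
$$
for coprime $p,q\in\cP(\fp)$, where $q$ divides a power of the $K$-invariant extension of $\Delta^2$. In particular $q$ is homogeneous, and $q|_\fa$ is a non-zero multiple of a product of $\deg q$ roots.

Suppose that $\deg q>0$. Then $q$ vanishes on $w\cdot\ker\ga$ for some $w\in N_K(\fa)$ and $\ga\in\Pi$. Choose $H_1\in\ker\ga$ on which only the roots proportional to $\ga$ vanish. Then $\fp=\fq_\ga+[\fk,H_1]$, so the map $K\times\fq_\ga\to\fp$, $(k,Y)\mapsto k\cdot Y$, is a submersion at $(w,H_1)$. The function $g_\ga$ is real analytic, by $K$-finiteness, and $q(k\cdot Y)g_\ga(k,Y)=p(k\cdot Y)$. Thus $q$ divides $p$ in the ring of convergent power series at $w\cdot H_1$. By faithful flatness it does so in the local ring of $\cP(\fp)$ at that point. Since $p$ and $q$ are coprime, $q(w\cdot H_1)\neq0$, a contradiction. So $q$ is constant.
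\end{proof}

\begin{prop}\label{p:hecke}
An element of $\cR$ belongs to $\hH$ if and only if it belongs to $\cB_\ga$ for every $\ga\in\Pi$.
\end{prop}

\begin{proof}
Let $p$ belong to all $\cB_\ga$, and let $p_n$ be its leading homogeneous part, of degree $n$. For $y\in K$ put $F_y(k,H)=p_n(H;k^{-1},k^{-1}y)$. Expand the $\ga$-slice $p_{\nu,k^{-1},k^{-1}y}$ in monomials $\nu^b$. The coefficient of $\nu^b$ belongs to $\hH_\ga$ and has degree at most $n-|b|$. Lemma \ref{l:symbol} for $G_\ga$ gives
$$
F_y(ku,\nu+z\ga)=\sum_b\nu^b\,\sigma_b(u\cdot z\ga,e),\qquad u\in K_\ga,
$$
with $\sigma_b(\cdot,e)$ polynomial. So Lemma \ref{l:polar} applies, and $F_y(k,H)=\sigma(k\cdot H,y)$ with $\sigma(\cdot,y)$ a polynomial. By uniqueness, $\sigma$ is homogeneous of degree $n$ and $K$-finite in $y$. Hence $p_n$ has the form \eqref{e:symbol}. Subtracting an element of $\hH$ we lower the degree of $p$, and we conclude by induction. The converse was noted above.
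\end{proof}

\begin{thm}\label{t:red}
A function $\gf\in\cF$ belongs to $\cF^A$ if and only if, for every $\ga\in\Pi$, all its $\ga$-slices belong to $\cF^A_\ga$.
\end{thm}

\begin{proof}
Necessity is Lemma \ref{l:ind}. Conversely, let $\gf\in\cF_\vt$ satisfy the condition. By Lemmas \ref{l:B} and \ref{l:closure}, $\gf$ lies in the closure of $\cR_\vt\cap\bigcap_\ga\cB_\ga$. This intersection is $\hH_\vt$, by Proposition \ref{p:hecke}.
\end{proof}

\subsection{Descent of condition (E)}

\begin{lemma}\label{l:E}
If $\gf\in\cF_\vt$ satisfies {\rm(E)}, then its $\ga$-slices satisfy {\rm(E)} for $G_\ga$.
\end{lemma}

\begin{proof}
For a Harish-Chandra module $X$ of $G_\ga$, let
$$
I_\nu(X)=\Ind_{P_\ga}^G\big((\Ind_{G_\ga}^{MG_\ga}X)\otimes\nu\big).
$$
This admissible module is realized on the $K$-finite functions $F\colon K\to X$ with $F(uk)=u\cdot F(k)$ for $u\in K_\ga$. Let $\chi(y^{-1}y')$ be the kernel of $P_\vt$ on $C(K)$. We define maps $\mathrm{ev}_k\colon I_\nu(X)\to X$ and $\iota_{k'}\colon X\to I_\nu(X)$, both natural in $X$, by
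$$
\mathrm{ev}_kF=F(k),\qquad(\iota_{k'}x)(y)=\int_{K_\ga}\chi(y^{-1}uk')\,u\cdot x\;du.
$$
If $X$ is a principal series module $\pi_{\eta,z}$ of $G_\ga$, then $I_\nu(X)$ is a direct sum of modules $\pi_{\xi,\gl}$, with $\gl=\nu+z\ga$. The direct sum $\gf(\gl)$ of the operators $\gf(\xi,\gl)$ acts on the functions $y\mapsto F(y)(e)$ by the kernel $\gf(\gl;\cdot,\cdot)$. Therefore
\begin{equation}\label{e:slice}
\gf_{\nu,k,k'}(\eta,z)=\mathrm{ev}_k\circ\gf(\gl)\circ\iota_{k'}.
\end{equation}

Now fix an irreducible $X$ and two embeddings $T_i\colon X\to\pi_{\eta_i,z_i}$. The identity component of $MG_\ga$ is the product of $G_\ga$ and a compact group commuting with it. By Clifford theory, $\Ind_{G_\ga}^{MG_\ga}X$ is thus a direct sum of irreducible modules $\sigma$. Only finitely many of the summands $\Ind_{P_\ga}^G(\sigma\otimes\nu)$ contain a $K$-type from $\vt$.

These finitely many summands are irreducible for $\nu$ in a dense subset of a non-empty open set. Indeed, by the Langlands classification, the standard intertwining operator from $P_\ga$ to its opposite has irreducible image if $\Re\nu$ is sufficiently dominant. After embedding $\sigma$ in a principal series, this operator is the restriction of a product of rank one operators attached to roots not proportional to $\ga$. So it is injective for $\nu$ outside countably many hyperplanes.

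For such $\nu$, condition (E) applied to each summand gives one operator $B$ on $I_\nu(X)$ with $\gf(\nu+z_i\ga)I_\nu(T_i)=I_\nu(T_i)B$ for $i=1,2$. By \eqref{e:slice},
$$
\gf_{\nu,k,k'}(\eta_i,z_i)\,T_i=T_i\,B',\qquad B'=\mathrm{ev}_k\circ B\circ\iota_{k'}.
$$
The existence of such a $B'$ is a linear condition on a holomorphic function of $\nu$ with values in a finite dimensional space. Hence it holds for all $\nu$.
\end{proof}

\section{Groups of real rank one}\label{s:one}

In this section $G$ is connected and simple, with finite center and real rank one, and $\Pi=\{\ga\}$. We identify $z\ga$ with $z$, so that $\rho=\frac12m_\ga+m_{2\ga}$ in terms of the root multiplicities. Put $d=1$ if $2\ga\in\Sigma$, and $d=0$ otherwise. In the latter case $\fg\simeq\mathfrak{so}(n,1)$. Let $w\in N_K(\fa)$ represent the reflection.

\subsection{Intertwining operators}
We list the classical facts that we need; see \cite{KS} and \cite[Ch.~5 and 10]{Wa}. Integration over $K$ pairs $\pi_{\xi,z}$ invariantly with $\pi_{\xi^*,-z}$. We normalize $d\bar n$ on $\bar N=\theta N$ so that this pairing is also given by integration over $\bar N$. The integral $J_zv(k)=\int_{\bar N}v_z(\bar nk)\,d\bar n$ converges for $\Re z>0$ and extends meromorphically. The operator $\cJ(z)v=(J_zv)(w^{-1}\,\cdot\,)$ intertwines $\pi_{\xi,z}$ with $\pi_{w\xi,-z}$, and has irreducible image if $\Re z>0$. Moreover,
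\begin{equation}\label{e:mu}
\inp{J_zv}{J_{-z}\tilde v}=\mu_\xi(z)^{-1}\inp v{\tilde v},\qquad v\in V_\xi,\quad\tilde v\in V_{\xi^*},
\end{equation}
where $\mu_\xi(z)=\mu_{\xi^*}(-z)=\mu_{w\xi}(-z)$ is the Plancherel density. Outside a countable set, $\cJ(z)$ is an isomorphism of irreducible modules. Hence (E) implies the meromorphic identity
\begin{equation}\label{e:KS}
\cJ(z)\,\gf(\xi,z)=\gf(w\xi,-z)\,\cJ(z).
\end{equation}

Let $\beta=(d+1)\ga$. We call $Y\in\fg_{-\beta}$ normalized if it is the image of $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ under an embedding of $\mathfrak{sl}(2,\R)$ which respects the Cartan involutions. Then $\gamma=\exp\pi(Y+\theta Y)$ is central in $M$ and, up to inversion, independent of $Y$. Harish-Chandra's explicit formula (\cite{HC}, see also \cite[\S10.5]{Wa}) says that $\mu_\xi$ is a polynomial if $G$ has no compact Cartan subgroup. Otherwise it is a polynomial times
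$$
\frac{\sin\pi z_\beta}{\cos\pi z_\beta-\frac12(-1)^{\rho_\beta}(\xi(\gamma)+\xi(\gamma)^{-1})},
$$
where $z_\beta$ and $\rho_\beta$ are the values of $z\ga$ and $\rho\ga$ on the coroot of $\beta$. If $d=0$ in the second case, then $z_\beta=2z$ and $\rho_\beta=m_\ga$ is odd. We only need the following consequence.
\begin{enumerate}
\item[(F1)] The poles of $\mu_\xi$ are simple. If $d=0$ and $z_0\in\frac12\Z$ is a pole, then $\xi(\gamma)=-(-1)^{2z_0}$.
\end{enumerate}
We also use one property of the composition series for $\mathfrak{so}(n,1)$. See \cite{Th} and \cite{Co} for $n\geq3$; for $n=2$ it is immediate from formula \eqref{e:sl2} below.
\begin{enumerate}
\item[(F2)] If $d=0$ and $\Re z>0$, then $\ker\cJ(z)$ is a direct sum of at most two irreducible modules.
\end{enumerate}

\subsection{Expansions of matrix coefficients}
Define $a_r\in A$ by $a_r^\ga=r$.

\begin{lemma}\label{l:exp}
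Let $v\in V_\xi$, $\tilde v\in V_{\xi^*}$ and $f_z(x)=\inp{\pi_{\xi,z}(x)v}{\tilde v}$. There is an $\ep\in(0,1)$, depending only on $\xi$ and the $K$-types involved, such that
$$
f_z(k_1^{-1}a_rk_2)=r^{\rho+z}F^+(z,r,k_1,k_2)+r^{\rho-z}F^-(z,r,k_1,k_2),\qquad0<r<\ep^2,
$$
where the functions $F^\pm$ have the following properties.
\begin{enumerate}
\item[(a)] They are holomorphic in $z\in\C$ and $|r|<\ep^2$, except for at most simple poles along $z\in\frac12\Z$.
\item[(b)] At $r=0$ we have $F^+=\inp{v(k_2)}{J_{-z}\tilde v(k_1)}$ and $F^-=\inp{J_zv(wk_2)}{\tilde v(wk_1)}$.
\item[(c)] The poles of $\mu_\xi(z)F^\pm$ have order at most $d+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By $K$-finiteness we may take $k_1=k_2=e$. Let $\delta_x(\bar n)=a_x^{-1}\bar na_x$, and let $\mathbb S$ be the exponential of a sphere about $0$ in $\bar{\mathfrak n}$. In the coordinates $\bar n=\delta_x\omega$, $\omega\in\mathbb S$, we have $d\bar n=x^{2\rho-1}dx\,d\omega$. Hence
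\begin{equation}\label{e:mellin}
f_z(a_r)=r^{\rho+z}\int_0^\infty\!\!\int_{\mathbb S}\inp{v_z(\delta_{rx}\omega)}{\tilde v_{-z}(\delta_x\omega)}\,d\omega\;x^{2\rho}\,\frac{dx}x.
\end{equation}
Write $\omega\in Nma\,\omega'w$ with $ma\in MA$ and $\omega'\in\bar N$, by the Bruhat decomposition. Then $\delta_x\omega\in Nma\,a_x^{-2}\,\delta_{1/x}(\omega')w$. Since $v$, $\tilde v$ and the Iwasawa projections are real analytic, there are expansions
$$
v_z(\delta_x\omega)=\sum_{j\geq0}x^jv_j(z,\omega),\qquad
\tilde v_{-z}(\delta_x\omega)=x^{2z-2\rho}\sum_{l\geq0}x^{-l}\tilde v_l(z,\omega),
$$
for $x\leq\ep$ and $x\geq1/\ep$ respectively, with $\ep$ independent of $z$. The coefficients are entire in $z$. For small $\ep$ they are $O((2\ep)^{-j})$ and $O((2\ep)^{-l})$, uniformly in $\omega$ and locally uniformly in $z$.

Split the integral \eqref{e:mellin} at $x=1/\ep$ and $x=\ep/r$. By the first expansion, the range $x\leq1/\ep$ contributes $r^{\rho+z}$ times a holomorphic function of $(z,r)$. In the range $x\geq\ep/r$ we put $y=rx$ and use the second expansion. As $v_z(\delta_y\omega)=O(y^{-2\Re z-2\rho})$, this range contributes $r^{\rho-z}$ times a holomorphic function. With $c_{jl}(z)=\int_{\mathbb S}\inp{v_j}{\tilde v_l}\,d\omega$, the middle range contributes
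\begin{equation}\label{e:middle}
\sum_{j,l}\frac{c_{jl}(z)}{2z+j-l}\left(\ep^{2z+j-l}\,r^{\rho-z+l}-\ep^{-2z-j+l}\,r^{\rho+z+j}\right).
\end{equation}
After removal of the factors $r^{\rho\mp z}$, both series converge geometrically for $|r|<\ep^2$. This proves (a).

For $\Re z<0$, the constant terms of the parts with the factor $r^{\rho+z}$ add up to $\int_{\bar N}\inp{v(e)}{\tilde v_{-z}(\bar n)}\,d\bar n$. This gives the first formula in (b). The second follows from it, since $f_z(a)=\inp{\pi_{\xi,z}(w)v}{\pi_{\xi^*,-z}(aw)\tilde v}$ for $a\in A$.

If $d=1$, then (c) follows from (a) and (F1). Let $d=0$, and let $z_0\in\frac12\Z$ be a pole of $\mu_\xi$. We take $\mathbb S$ to consist of the elements $\exp Y$ with $Y$ normalized. Put $U=Y+\theta Y$ and $y=1/x$. The Iwasawa decomposition in $\mathrm{SL}(2,\R)$ and its covers gives
$$
\tilde v_{-z}(\exp xY)=x^{2z-2\rho}(1+y^2)^{z-\rho}\;\tilde v\big(\exp((\tfrac\pi2-\arctan y)U)\big).
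$$
Replacing $(Y,y)$ by $(-Y,-y)$ multiplies the argument of $\tilde v$ by $\gamma^{-1}$. By (F1) we obtain $\tilde v_l(z,\omega^{-1})=-(-1)^{l+2z_0}\tilde v_l(z,\omega)$. Also $v_j(z,\omega^{-1})=(-1)^jv_j(z,\omega)$, and $d\omega$ is invariant under inversion. Hence $c_{jl}=0$ whenever $l-j=2z_0$. By \eqref{e:middle}, $F^\pm$ is regular at $z_0$, and (c) follows.
\end{proof}

Let $f_z^\pm$ denote the two terms in the lemma. For $2z\notin\Z$ they are determined by $f_z$, and so define functions on the open set $G'=\bigcup_{0<r<\ep^2}Ka_rK$.

We normalize the Casimir operator $\Omega$ so that it acts in $\pi_{\xi,z}$ by $z^2+b_\xi$, for a constant $b_\xi=b_{\xi^*}=b_{w\xi}$. On functions of given $K$-types, the radial part of $\Omega$ is a polynomial in $r\partial_r$ with coefficients holomorphic for $|r|<1$. Hence $f_z^+$ and $f_z^-$ are both eigenfunctions of $\Omega$ on $G'$, with eigenvalue $z^2+b_\xi$.

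\subsection{The Wronskian}
For smooth functions $f,g$ on $G'$, put
$$
[f,g]_r=(r^{-1}-r)^{m_\ga}(r^{-2}-r^2)^{m_{2\ga}}\int_{K\times K}(f\,r\partial_rg-g\,r\partial_rf)(k_1^{-1}a_rk_2)\,dk_1dk_2.
$$
The operator $\Omega$ is the Laplacian of a bi-invariant pseudo-Riemannian metric on $G$, for which $r\partial_r$ is a normal field of constant length to the hypersurfaces $Ka_rK$. By Green's formula, $[f,g]_r$ is independent of $r$ if $f$ and $g$ are eigenfunctions of $\Omega$ with the same eigenvalue. In that case we omit the subscript.

For $T\in\End(V_\xi)_{K\times K}$, the function $x\mapsto\tr(T\pi_{\xi,z}(x^{-1}))$ is a sum of matrix coefficients of $\pi_{\xi^*,-z}$. We write $\Phi_\xi(z,T)$ for its part with the factor $r^{\rho+z}$. By Lemma \ref{l:exp}(c), the poles of $\mu_\xi(z)\Phi_\xi(z,T)$ have order at most $d+1$.

\begin{lemma}\label{l:orth}
Let $f(x)=\inp{\pi_{\eta,y}(x)v}{\tilde v}$. Assume that $y^2+b_\eta=z^2+b_\xi$ and $2y,2z\notin\Z$. If $z\pm y\notin\Z$, or if $y=z$ and $\eta\neq\xi$, then $[f,\Phi_\xi(z,T)]=0$. If $(\eta,y)=(\xi,z)$, then
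$$
[f,\Phi_\xi(z,T)]=\frac{2z}{\dim\xi\;\mu_\xi(z)}\,\inp{Tv}{\tilde v}.
$$
\end{lemma}

\begin{proof}
The constant $[f^\pm,\Phi_\xi(z,T)]$ equals $r^{z\pm y}$ times a power series in $r$. So it vanishes if $z\pm y\notin\Z$. It remains to compute $[f^-,\Phi_\xi(z,T)]$ for $y=z$, which we do by letting $r\to0$. We may assume that $T=\inp{\cdot}{\tilde u}\,u$. By Lemma \ref{l:exp}(b), the limit is
$$
2z\int_{K\times K}\inp{J_zv(k_2)}{\tilde v(k_1)}\,\inp{u(k_1)}{J_{-z}\tilde u(k_2)}\,dk_1dk_2.
$$
Replace $k_2$ by $mk_2$ and integrate over $M$. By Schur orthogonality we obtain $0$ if $\eta\neq\xi$, and otherwise $2z(\dim\xi)^{-1}\inp{J_zv}{J_{-z}\tilde u}\inp u{\tilde v}$. Now apply \eqref{e:mu}.
\end{proof}

Fix $\vt$, and for $s_0\in\C$ put
$$
S(s_0)=\{(\xi,z)\in\Xi_\vt\times\C\mid z^2+b_\xi=s_0\}.
$$
The $z$-derivatives of the matrix coefficients at a point of $S(s_0)$ are generalized eigenfunctions of $\Omega$ for the eigenvalue $s_0$. Generalized eigenspaces are linearly independent. Hence, on $\cF_\vt$, every relation is a sum of relations each of which is supported in one set $S(s_0)$.

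\begin{prop}\label{p:crit}
Let $\gf\in\cF_\vt$ satisfy \eqref{e:KS}. Assume that $\mu_\xi(z)\Phi_\xi(z,\gf(\xi,z))$ is holomorphic at $z_0$, for every $(\xi,z_0)\in S(s_0)$ with $\Re z_0\geq0$. Then $\gf$ satisfies all relations supported in $S(s_0)$.
\end{prop}

\begin{proof}
For $\xi\in\Xi_\vt$ choose a holomorphic solution $z_\xi(t)$ of $z^2+b_\xi=s_0+t^2$ near $t=0$, depending only on $b_\xi$, with $\Re z_\xi(0)\geq0$. If $b_\xi=s_0$ we take $z_\xi(t)=t$. Put
$$
g_t=\sum_{\xi\in\Xi_\vt}\left.\frac{\dim\xi\;\mu_\xi(z)}{2z}\,\Phi_\xi(z,\gf(\xi,z))\right|_{z=z_\xi(t)}.
$$
Let $\eta\in\Xi_\vt$ and $f_y(x)=\inp{\pi_{\eta,y}(x)v}{\tilde v}$. We claim that, for small $t$ outside a countable set,
\begin{equation}\label{e:repr}
[f_y,g_t]=\inp{\gf(\eta,y)v}{\tilde v}\qquad\mbox{if}\quad y^2+b_\eta=s_0+t^2.
\end{equation}
If $b_\xi\neq b_\eta$, the product of the two functions $z_\xi\pm z_\eta$ is a non-zero constant. As $z_\xi$ is not constant, neither of them is. So for $y=z_\eta(t)$ the claim follows from Lemma \ref{l:orth}. For $y=-z_\eta(t)$, the isomorphism $\cJ(y)$ turns $f_y$ into a matrix coefficient at the point $(w\eta,z_{w\eta}(t))$. The claim then follows from the first case and \eqref{e:KS}.

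By assumption, $g_t$ has at most a simple pole at $t=0$. Its even part is therefore holomorphic, say $\frac12(g_t+g_{-t})=\sum_jt^{2j}G_j$ with $G_j\in C^\infty(G')$. By continuity, \eqref{e:repr} holds for this even part and all small $t$. Fix $r\in(0,\ep^2)$, and define a compactly supported distribution $u_n$ on $G$ by
$$
u_n(f)=\sum_{j=0}^n\,[(\Omega-s_0)^jf,\,G_j]_r,\qquad f\in C^\infty(G).
$$
Since $(\Omega-s_0)f_y=t^2f_y$, we have
$$
u_n(f_y)=\inp{\gf(\eta,y)v}{\tilde v}+O\big((y^2+b_\eta-s_0)^{n+1}\big)
$$
near each point of $S(s_0)$. A relation of order at most $n$ supported in $S(s_0)$ is an identity in $C^\infty(G)$ between derivatives of functions $f_y$. Applying $u_n$ to it, we obtain the same identity for $\gf$.
\end{proof}

\subsection{Sufficient conditions}

\begin{thm}\label{t:one}
If $2\ga\in\Sigma$, then $\cF^A=\cF^{(1)}$. If $2\ga\notin\Sigma$, then every $\gf\in\cF$ which satisfies {\rm(E)} belongs to $\cF^A$.
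\end{thm}

\begin{proof}
Let $\gf\in\cF_\vt$ satisfy the relevant condition; then \eqref{e:KS} holds. Fix $s_0$. It suffices to verify the hypothesis of Proposition \ref{p:crit} after subtracting an element of $\hH_\vt$ from $\gf$. If $2\ga\in\Sigma$, we may arrange by Corollary \ref{c:jets} that the $1$-jets of $\gf$ vanish on $S(s_0)$. The hypothesis then follows from Lemma \ref{l:exp}(c).

Let $2\ga\notin\Sigma$. Up to equivalence, finitely many irreducible modules $X$ embed in the $\pi_{\xi,z}$ with $(\xi,z)\in S(s_0)$. By the density theorem, one element of $\HH_\vt$ acts on each of them as $\gf(X)$. So we may assume that $\gf$ annihilates all irreducible submodules at the points of $S(s_0)$. Let $(\xi,z_0)$ be such a point. If $\Re z_0=0$, then $\pi_{\xi,z_0}$ is unitary, so that $\gf(\xi,z_0)=0$, and Lemma \ref{l:exp}(c) applies again.

Let $\Re z_0>0$. We restrict all operators to the $K$-types in $\vt$. By (F2), $\gf(\xi,z_0)$ vanishes on $\ker\cJ(z_0)$. Its image lies in $\ker\cJ(z_0)$, by \eqref{e:KS}, because $\gf(w\xi,-z_0)$ annihilates the irreducible image of $\cJ(z_0)$.

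By \eqref{e:mu}, $J_z^{-1}$ is the transpose of $\mu_\xi(z)J_{-z}$. By Lemma \ref{l:exp}(b) and (c), this operator has at most a simple pole at $z_0$. Hence $C(z)=(z-z_0)\cJ(z)^{-1}$ is holomorphic at $z_0$. Differentiating $C(z)\cJ(z)=z-z_0$, we see that $\ker\cJ(z_0)\subset\mathrm{im}\,C(z_0)$. Consequently $\gf(\xi,z_0)=C(z_0)B\cJ(z_0)$ for some operator $B$ on $(V_{w\xi})_\vt$. Write
$$
\gf(\xi,z)=C(z)B\cJ(z)+(z-z_0)\psi(z),
$$
with $\psi$ holomorphic at $z_0$. Then
$$
\tr(\gf(\xi,z)\pi_{\xi,z}(x^{-1}))=(z-z_0)\big\{\tr(B\pi_{w\xi,-z}(x^{-1}))+\tr(\psi(z)\pi_{\xi,z}(x^{-1}))\big\}.
$$
Take the parts with the factor $r^{\rho+z}$, and multiply by $\mu_\xi(z)=\mu_{w\xi}(-z)$. By Lemma \ref{l:exp}(c), each term in braces gives at most a simple pole. So the hypothesis of Proposition \ref{p:crit} holds at $z_0$.
\end{proof}

\section{The necessity of first derivatives}\label{s:sharp}

\subsection{A divisibility property in rank one}
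We keep the notation of Section \ref{s:one}, and assume that $2\ga\in\Sigma$. We identify $M\backslash K$ with the sphere $K\cdot\ga\subset\fp$, by $Mk\mapsto k^{-1}\cdot\ga$.

We use the following results of Kostant \cite{Ko}, see also \cite[Ch.~III, \S11]{He}. The $K$-module $V_1$ is multiplicity free. For each $j\geq1$ it has an irreducible subspace $E$, consisting of harmonic polynomials homogeneous of degree $2j$, such that $\pi_{1,z}(\sym\,e)1=Q(z)e$ for $e\in E$, where
$$
Q(z)=c\prod_{i=0}^{j-1}(z+\rho+2i)(z+\rho+1-m_{2\ga}+2i),\qquad c>0.
$$
As $m_{2\ga}$ is odd, we may take $j=(m_{2\ga}+1)/2$. Then $Q$ has a double zero at $-\rho$. Let $P_E\in\cS$ be the orthogonal projection of $V_1$ onto $E$, extended by $0$ for $\xi\neq1$.

\begin{lemma}\label{l:double}
Let $q$ be an even entire function with $qP_E\in\cF^A$. Then $q$ is divisible by $q_0(z)=Q(z)Q(-z)$. In particular, $q(\rho)=q'(\rho)=0$.
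\end{lemma}

\begin{proof}
Let $(e_i)$ be an orthonormal basis of $E$, let $u_i=\sym\,e_i$, and let $u_i^*$ be its formal adjoint. The Hermitian adjoint of $\pi_{1,z}(u_i^*)$ is $\pi_{1,-\bar z}(u_i)$. Hence the element $\sum_iu_i*dk*u_i^*$ of $\HH$ has transform $q_0P_E$. Applying polynomials in $\Omega$ and passing to the closure, we see that $q_0q_1P_E\in\cF^A$ for every even entire $q_1$. After division with remainder we may thus assume that $q$ is an even polynomial of degree $m<4j$, and we must show that $q=0$.

By Lemma \ref{l:closure}, $qP_E\in\hH$. If $q\neq0$, Lemma \ref{l:symbol} shows that
$$
Y\mapsto|Y|^{m-4j}\sum_ie_i(Y)\,\overline{e_i(y^{-1}\cdot Y)}
$$
is a polynomial on $\fp$, for every $y\in K$. Since the image of $K$ spans $\End(E)$, the function $|Y|^{m-4j}e_1\bar e_1$ is a polynomial too. Now $|Y|^2$ is prime in $\cP(\fp)$, because $\dim\fp\geq3$. So it divides $e_1$ or $\bar e_1$. This is impossible for a non-zero harmonic polynomial.
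\end{proof}

\subsection{Groups of arbitrary rank}
Let $G$ be arbitrary again.

\begin{prop}\label{p:sharp}
If $\Sigma$ is not reduced, then $\PW^{(0)}(G,K)\neq\PW^A(G,K)$.
\end{prop}

\begin{proof}
Choose $\ga\in\Pi$ with $2\ga\in\Sigma$, and let $E$ and $\rho_\ga$ be the objects $E$ and $\rho$ for $G_\ga$. Choose $\vt$ containing the trivial $K$-type, and so large that $E$ lies in the image of the restriction map $R\colon(V_1)_\vt\to C(M_\ga\backslash K_\ga)$.

The module $\pi_{1,\gl}$ is irreducible for some $\gl$. Hence there is a polynomial $p_0\neq0$ such that $\pi_{1,\gl}(\HH_\vt)=\End((V_1)_\vt)$ whenever $p_0(\gl)\neq0$. Let $p_1$ be the product of the distinct irreducible factors of $\prod_{w\in W}p_0(w\gl)$ which are not proportional to roots. It transforms by a character of $W$ and vanishes identically on no root hyperplane, so it is $W$-invariant. Put $p=\Delta^2p_1$, with $\Delta$ as in the proof of Lemma \ref{l:polar}. Then $p$ vanishes to order at most one along the hyperplane $\ga^\perp+\rho_\ga\ga$. Choose $\nu\in\ga^\perp$ such that $z\mapsto p(\nu+z\ga)$ has at most a simple zero at $\rho_\ga$. Choose $\psi\in\PW(\fa)^W$ with $\psi(\nu+\rho_\ga\ga)\neq0$, put $q=p\psi$, and define
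$$
\gf(1,\gl)=q(\gl)P_\vt,\qquad\gf(\xi,\gl)=0\quad(\xi\neq1).
$$

The slice $\gf_{\nu,e,e}$ equals $q(\nu+z\ga)RR^*$, and the $K_\ga$-equivariant operator $RR^*$ acts on $E$ by a positive scalar. If $\gf$ belonged to $\cF^A$, then Lemma \ref{l:ind} and projection onto the $K_\ga$-type of $E$ would give $q(\nu+z\ga)P_E\in\cF_\ga^A$. This contradicts Lemma \ref{l:double}.

It remains to show that $\gf\in\cF^{(0)}$. Let $\Lambda$ be finite and $W$-stable, and let $\gl_0\in\Lambda$ with $q(\gl_0)\neq0$. By linearity it suffices to find $h\in\HH_\vt$ such that $\hat h$ equals $P_\vt$ on $\{1\}\times W\gl_0$ and vanishes on the rest of $M^\wedge\times\Lambda$.

Let $P_1$ be the projection of $V_1$ onto the constants. The transforms of the bi-$K$-invariant elements of $\HH$ form the space $\cP(\fadc)^WP_1$, see \cite[Lemma 5.16]{BS}. Take such an element $c$ whose polynomial is $1$ on $W\gl_0$ and $0$ on the rest of $\Lambda$. Since $\End((V_1)_\vt)$ is a simple algebra, there are $a_i,b_i\in\HH_\vt$ such that $h=\sum_ia_i*c*b_i$ acts as $P_\vt$ at $(1,\gl_0)$. The $\HH_\vt$-modules $(V_1)_\vt$ at the points $w\gl_0$ are simple, and the bi-$K$-invariant elements act on their $K$-fixed lines by the same character. So these modules are isomorphic, and $h$ has the required properties.
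\end{proof}

\section{The Paley--Wiener space}\label{s:main}

\subsection{Proof of the main theorem}

\begin{thm}\label{t:main}
Let $G$ be a real reductive group of the Harish-Chandra class. For $\gf\in\cF$ the following conditions are equivalent:
\begin{enumerate}
\item[(a)] $\gf$ satisfies all Arthur--Campoli relations;
\item[(b)] $\gf$ satisfies the Arthur--Campoli relations of order at most one;
\item[(c)] $\gf$ satisfies {\rm(E)}, and {\rm(D$_\ga$)} for every $\ga\in\Pi$ with $2\ga\in\Sigma$.
\end{enumerate}
Thus projection onto the $P_0$-component maps $\PW^D(G,K)$ isomorphically onto the space of $\gf\in\PW(\fa)\otimes\cS$ satisfying {\rm(c)}, and this space equals $\PW^A(G,K)=\PW^{(1)}(G,K)$. It equals $\PW^{(0)}(G,K)$ if and only if $\Sigma$ is reduced.
\end{thm}

\begin{proof}
Clearly (a) implies (b), and (b) implies (c) by Corollary \ref{c:jets}. Assume (c), with $\gf\in\cF_\vt$, and let $\ga\in\Pi$. By Theorem \ref{t:red} it suffices to show that the $\ga$-slices of $\gf$ belong to $\cF^A_\ga$. If $2\ga\notin\Sigma$, this follows from Lemma \ref{l:E} and Theorem \ref{t:one}.

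Let $2\ga\in\Sigma$, and let $\Lambda$ be a finite subset of a line $\nu+\C\ga$. Apply Lemma \ref{l:BS} to the sum of the $\pi^{(\ga)}_{\xi,\gl}$ over $\Xi_\vt\times\Lambda$. By (D$_\ga$), there is an $f\in C_c^\infty(G,K)$, which we may take with $\hat f\in\cF_\vt$, such that $\hat f=\gf$ and $\partial_\ga\hat f=\partial_\ga\gf$ on $\Lambda$. By Lemma \ref{l:ind}, the slices $\gf_{\nu,k,k'}$ therefore belong to $\cF_\ga^{(1)}$. This space equals $\cF^A_\ga$ by Theorem \ref{t:one}, and (a) follows.

The assertion on $\PW^D(G,K)$ now follows from \cite[Thm.~5.11]{BS}. If $\Sigma$ is reduced, then (c) is just (E), which holds on $\cF^{(0)}$. Otherwise Proposition \ref{p:sharp} applies.
\end{proof}

No growth condition enters the equivalence of (a), (b) and (c). It therefore also applies to the Paley--Wiener space for $K$-finite distributions of \cite{BSch1}.

\subsection{An explicit description for split groups}
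Assume that $\fg$ is split. For $\ga\in\Pi$, let $U_\ga\in\fk$ correspond to $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ under an isomorphism $\fg(\ga)\simeq\mathfrak{sl}(2,\R)$ which respects the Cartan involutions. Each $\gf\in\cF$ has a finite expansion
$$
\gf(\gl;\exp(sU_\ga)k,\exp(tU_\ga)k')=\sum_{m,n}e^{i(ms-nt)}\,\gf^\ga_{m,n}(\gl;k,k').
$$
Here $m-n\in2\Z$. The numbers $m,n$ are rational, and integral if $G$ is linear. Put
$$
q_{m,n}(x)=\prod_{j=0}^{|m-n|/2-1}\big(x+1+\mathrm{sgn}(m-n)\,n+2j\big).
$$

\begin{cor}\label{c:split}
Let $\fg$ be split. A function $\gf\in\PW(\fa)\otimes\cS$ belongs to $\PW^A(G,K)$ if and only if, for all $\ga\in\Pi$ and all $m,n,k,k'$, the function
$$
\gl\mapsto\gf^\ga_{m,n}(\gl;k,k')\,/\,q_{m,n}(\inp\gl{\ga^\vee})
$$
is entire and invariant under the reflection $s_\ga$.
\end{cor}

\begin{proof}
The principal series of $G_\ga$ have bases $e_n(\exp sU_\ga)=e^{ins}$, on which the raising and lowering operators act by
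\begin{equation}\label{e:sl2}
\pi_{\eta,z}(E_\pm)e_n=\tfrac12(2z+1\pm n)\,e_{n\pm2}.
\end{equation}
By the Poincar\'e--Birkhoff--Witt theorem, the $(m,n)$-component of $\hH_\ga$ is therefore $q_{m,n}(2z)\,\C[z^2]$. Its closure consists of the products of $q_{m,n}(2z)$ with even entire functions. Since $\inp{\nu+z\ga}{\ga^\vee}=2z$, the result follows from Theorem \ref{t:red}.
\end{proof}

\end{document}
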